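\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[bookmarksdepth=2]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Frac}{Frac}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Periodic billiard trajectories and the two-term Weyl law]{Periodic billiard trajectories and the two-term Weyl law in spaces of constant curvature}
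\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that periodic billiard trajectories form a set of measure zero in every bounded smooth domain in the hyperbolic space of any dimension. This is the hyperbolic version of Ivrii's conjecture, and it implies Weyl's two-term formula in every such domain. On the sphere, the length of almost every periodic trajectory is a multiple of $\pi$. In the Euclidean space, we prove Ivrii's conjecture for all but countably many stretchings of an arbitrary smooth domain, and for piecewise algebraic domains given by a polynomial whose leading form is not divisible by $|x|^2$. In the smooth domains of these two classes, the two-term law for the Laplace and the fractional Laplace operators therefore holds with no dynamical assumption. The conjecture for a prescribed Euclidean domain remains open.
\end{abstract}

\maketitle

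\section{Introduction and statement of the results}

Two-term asymptotic formulae for eigenvalues are well understood in dimension one. For the fractional Laplace operator $(-\Delta)^{\alpha/2}$ in $(-a, a)$, with zero exterior condition, it was shown in~\cite{kkms,k12} that
\begin{equation}
\label{eq:interval}
 \lambda_n^{1/\alpha} = \tfrac{n \pi}{2 a} - \tfrac{(2 - \alpha) \pi}{8 a} + o(1) .
\end{equation}
Kaleta, Kwa\'snicki and Ma{\l}ecki~\cite{kkm} extended this to a wide class of operators $\psi(-\Delta)$, and Zhang~\cite{zhang} found the next term in~\eqref{eq:interval}. In dimension $d \ge 2$ the corresponding formulae are due to Ivrii, see~\cite{i80} for $-\Delta$ and~\cite{i17} for $(-\Delta)^{\alpha/2}$. They are conditional: periodic billiard trajectories are required to form a set of measure zero. Ivrii conjectured in 1980 that every smooth Euclidean domain has this property, which would settle Weyl's conjecture on the second term. For the fractional Laplace operator, the removal of the condition is listed as an open problem in~\cite[Section~1.5]{zhang}. In this article we remove it completely in the hyperbolic space, and up to countably many stretchings of a given domain in the Euclidean space.

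Let $d \ge 2$, and let $D$ be a bounded open subset of the Euclidean space $\R^d$, the hyperbolic space $\Hyp^d$ or the unit sphere $\Sph^d$. The word \emph{smooth} means $C^\infty$. A \emph{periodic trajectory} is a closed path which follows geodesics in $D$ and has finitely many specular reflections, each of them transversal and at a point near which $\partial D$ is a smooth hypersurface. We call $D$ \emph{non-periodic} if the unit vectors tangent to periodic trajectories form a null set for the Liouville measure. When $\partial D$ is smooth, trajectories which are tangent to $\partial D$, or which reflect infinitely often in finite time, form a null set (see~\cite{cfs,sv}), so this is the usual condition. Our main results are the following two theorems.

\begin{theorem}
\label{th:curved}
Every bounded open set $D \sub \Hyp^d$ with smooth boundary is non-periodic. The same is true for $D \sub \Sph^d$ if trajectories whose length is an integer multiple of $\pi$ are disregarded.
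\end{theorem}

\begin{theorem}
\label{th:flat}
Let $D \sub \R^d$ be a bounded open set.
\begin{enumerate}
\item[(a)] If $\partial D$ is smooth, then $D_r = \{ (r x_1, x_2, \dots, x_d) : x \in D \}$ is non-periodic for all but countably many $r > 0$.
\item[(b)] If $\partial D$ is contained in the zero set of a real polynomial whose homogeneous part of top degree is not divisible by $|x|^2$, then $D$ is non-periodic.
\end{enumerate}
\end{theorem}

Denote by $\omega_d$ the volume of the unit ball in $\R^d$. Ivrii's theorem~\cite{i80} asserts that on a compact non-periodic Riemannian manifold $D$ with smooth boundary, the eigenvalues of $-\Delta$ satisfy
\begin{equation}
\label{eq:weyl}
 \# \{ n : \lambda_n \le \mu^2 \} = \frac{\omega_d |D|}{(2 \pi)^d} \, \mu^d \mp \frac{\omega_{d - 1} |\partial D|}{4 (2 \pi)^{d - 1}} \, \mu^{d - 1} + o(\mu^{d - 1})
\end{equation}
as $\mu \to \infty$, with the minus sign for the Dirichlet and the plus sign for the Neumann condition. By~\cite{i17}, in a bounded smooth non-periodic domain $D \sub \R^d$, the eigenvalues of $(-\Delta)^{\alpha/2}$ with zero exterior condition satisfy
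\begin{equation}
\label{eq:fweyl}
 \# \{ n : \lambda_n \le \mu^\alpha \} = \frac{\omega_d |D|}{(2 \pi)^d} \, \mu^d - c_{d,\alpha} |\partial D| \, \mu^{d - 1} + o(\mu^{d - 1}) ,
\end{equation}
where $c_{d,\alpha}$ depends only on $d$ and $\alpha$. Thus we immediately obtain the following result.

\begin{corollary}
\label{cor:weyl}
Formula~\eqref{eq:weyl} holds in every bounded smooth domain in $\Hyp^d$. For every bounded smooth domain $D \sub \R^d$ there is a countable set of $r > 0$ outside of which~\eqref{eq:weyl}, and~\eqref{eq:fweyl} for all $\alpha \in (0, 2)$, hold in $D_r$. They also hold in every smooth domain covered by Theorem~\ref{th:flat}(b).
\end{corollary}

Inverting~\eqref{eq:fweyl}, we get in these Euclidean domains the counterpart of~\eqref{eq:interval}:
\[
 \lambda_n^{1/\alpha} = 2 \pi \Bigl( \frac{n}{\omega_d |D|} \Bigr)^{1/d} + \frac{(2 \pi)^d c_{d,\alpha} |\partial D|}{d \, \omega_d |D|} + o(1) .
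\]

\begin{example}
Theorem~\ref{th:flat}(b) applies to $\{ x : x_1^4 + \dots + x_d^4 < p(x) \}$ for every polynomial $p$ of degree at most $3$, whether or not this set is convex. Since $|x|^2$ is irreducible over $\R$, it also applies to every set bounded by finitely many pieces of hyperplanes and of quadrics other than spheres.
\end{example}

\begin{example}
The exception made for the sphere in Theorem~\ref{th:curved} is necessary. All trajectories in a hemisphere are periodic, with length $2 \pi$. In an octant of $\Sph^2$ almost all trajectories are periodic, with length $\pi$.
\end{example}

\begin{remark}
We do not prove Ivrii's conjecture in its original form, because Theorem~\ref{th:flat}(a) says nothing about any prescribed value of $r$. The one step of the argument which fails for a fixed Euclidean metric is discussed in Remark~\ref{rem:circle}.
\end{remark}

Earlier results restrict either the number of reflections or the domain. Trajectories with three reflections form a null set in every smooth Euclidean domain, by the work of Rychlik~\cite{rychlik} for $d = 2$ and Vorobets~\cite{vorobets} for general $d$. Glutsyuk and Kudryashov~\cite{gk} settled the case of four reflections in the plane. In $\Hyp^2$ and $\Sph^2$, trajectories with three reflections were treated by Blumen, Kim, Nance and Zharnitsky~\cite{bknz}, and a condition on the length already appears there for the sphere. We know of no previous result which covers all smooth domains and all periods in any of the three geometries.

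For all periods at once, non-periodicity is known for a residual set of smooth domains, by a theorem of Petkov and Stojanov~\cite{ps}, and for special classes, such as convex domains with analytic boundary, see~\cite[Section~1.3]{sv}. Theorem~\ref{th:flat}(a) differs from the former result in that the domain is arbitrary and only one parameter is varied. The work closest to ours is that of Glutsyuk~\cite{g14,g17}, who introduced complexified billiards and isotropic lines to this problem. In~\cite{g14} he excluded open sets of trajectories with an \emph{odd} number of reflections for planar algebraic mirrors which avoid the circular points at infinity. Theorem~\ref{th:flat}(b) extends this to all periods and all dimensions.

Let us describe the idea of the proof. If periodic trajectories with $N$ reflections had positive measure, then near one of them the total length $L$ of the first $N$ segments would be constant to infinite order; this observation is standard, see~\cite{sv}. Suppose for a moment that the mirrors are algebraic, and move the first segment to a generic complex line on which the metric vanishes. Such \emph{isotropic} lines are reflected to isotropic lines. If no vertex degenerates, then in the limit every segment has length zero (modulo $\pi$ on the sphere, and modulo $i \pi$ in the hyperbolic space), and this determines the constant $L$. The degeneration is borrowed from~\cite{g14}, while the use of the length is what removes the restriction on $N$.

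Smooth mirrors have no complex continuation, and the main point of the article is that none is needed. We replace the limit by a discrete valuation on a field of formal power series, constructed one vertex at a time. The rotation of a line about its endpoint is a derivation which annihilates every function on the mirror. If this derivation is transversal to the family of isotropic lines, then all these functions are units for the valuation, so the vertex remains a generic point of its mirror. Transversality fails only when all lines through the limiting vertex are isotropic. In curved spaces there are no such points. In the Euclidean space they exist at infinity, but they move when the metric is stretched.

The article has two further sections. In Preliminaries we fix coordinates (Sections~\ref{sec:model} and~\ref{sec:chains}), pass to Taylor series (Section~\ref{sec:taylor}) and collect some facts about valuation rings (Section~\ref{sec:rings}). In Section~\ref{sec:proofs} we construct the valuation (Sections~\ref{sec:admissible}--\ref{sec:vertex}), use it to evaluate the length (Section~\ref{sec:length}) and prove both theorems (Section~\ref{sec:periodic}). An extension to hyperbolic manifolds is given in Section~\ref{sec:manifolds}. Two algebraic lemmas are proved in the Appendix.

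\section{Preliminaries}

\subsection{The projective model}
\label{sec:model}

Let $\kappa \in \{-1, 0, 1\}$ be the curvature. We use coordinates $x \in \R^d$ in which geodesics are straight lines. For $\kappa = -1$ this is the Beltrami--Klein model in the unit ball. For $\kappa = 1$ it is the central projection, which is defined off an equator and identifies antipodal points. The metric is $(1 + \kappa |x|^2)^{-2} G_x(u, u)$, where
\[
 G_x = (1 + \kappa |x|^2) I - \kappa x x^T , \qquad G_x(u, u) = |u|^2 + \kappa |x \wedge u|^2 .
\]
Note that $G_x(u, u)$ does not change when $x$ moves in the direction of $u$. If a geodesic arc of length $\ell$ has endpoints with coordinates $x$ and $x' = x + \tau u$, then
\begin{equation}
\label{eq:distance}
 S(\ell)^2 = \frac{\tau^2 G_x(u, u)}{(1 + \kappa |x|^2) (1 + \kappa |x'|^2)} \, ,
\end{equation}
where $S(\ell) = \sinh \ell$, $\ell$ or $\sin \ell$ for $\kappa = -1$, $0$ or $1$, respectively.

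The hypersurfaces at which reflections take place are called \emph{mirrors}. We introduce a real parameter $t$, on which the mirrors never depend, and we consider three settings simultaneously.
\begin{enumerate}
\item[(A)] $\kappa = \pm 1$, and $G_x$ is as above.
\item[(B)] $\kappa = 0$, and $G_x = I + t H$, where $H$ is a symmetric matrix which is not a multiple of $I$. Here $t$ ranges over the interval where $I + t H$ is positive definite.
\item[(C)] $\kappa = 0$, $G_x = I$, and the mirrors are contained in the zero set of a polynomial $f$ whose top-degree part $f_*$ is not divisible by $|x|^2$.
\end{enumerate}
In~(A) and~(C) nothing depends on $t$. Formula~\eqref{eq:distance} is valid in all three settings, and each of them is invariant under orthogonal changes of coordinates.

\subsection{Chains}
\label{sec:chains}

A \emph{chain} consists of \emph{vertices} $x^0, \dots, x^N$, lying on smooth mirrors $\Gamma_0, \dots, \Gamma_N$, and \emph{edges} $\Lambda_1, \dots, \Lambda_N$. The edge $\Lambda_j$ is a geodesic arc of length $\ell_j > 0$ from $x^{j - 1}$ to $x^j$, transversal to the mirrors at both ends, and the law of reflection holds at $x^1, \dots, x^{N - 1}$. The chain need not be closed. Its length is $L = \ell_1 + \dots + \ell_N$.

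Fix a chain, corresponding to a value $t_0$ of the parameter. By the implicit function theorem, nearby chains, with the same mirrors and with $t$ close to $t_0$, form a smooth manifold of dimension $2 d - 1$. After a rotation, we may assume that all vertices lie in our chart and no edge is parallel to the hyperplane $x_1 = 0$. Then each edge lies on a line
\[
 \{ (0, a) + \sigma u : \sigma \in \R \} , \qquad u = (1, b) ,
\]
where $a = (a_2, \dots, a_d)$ and $b = (b_2, \dots, b_d)$. By transversality, for each edge $(a, b, t)$ is a system of coordinates on the manifold of chains. We denote the corresponding derivatives by $\partial_{a_i}$, $\partial_{b_i}$ and $\partial_t$, and we associate with the edge the function
\[
 \eps = G_x(u, u) ,
\]
where $x$ is any point of the line. This is a polynomial in $a$, $b$ and $t$. In setting~(A),
\begin{equation}
\label{eq:eps}
 \eps = |u|^2 + \kappa \bigl( |u|^2 |a|^2 - (a \cdot b)^2 \bigr) .
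\end{equation}

Let $x$ be an endpoint of the edge, and let $x = x(s)$, $s = (s_2, \dots, s_d)$, be a parametrisation of its mirror. Then $(s, b, t)$ is another system of coordinates, and $a_i = x_i - b_i x_1$. The derivative in $t$ is the same in both systems. We denote the derivatives in $s_j$ and $b_i$ in the second system by $\partial_{s_j}$ and $\delta_i$. Thus $\delta_i$ rotates the edge about $x$, and
\begin{equation}
\label{eq:frames}
 \delta_i = \partial_{b_i} - x_1 \partial_{a_i} , \qquad \partial_{s_j} = \sum_{i = 2}^d J_{ji} \, \partial_{a_i} , \qquad J_{ji} = \partial_{s_j} x_i - b_i \, \partial_{s_j} x_1 .
\end{equation}
Observe that
\begin{equation}
\label{eq:det}
 \det J = \det(u, \partial_{s_2} x, \dots, \partial_{s_d} x) = \eta \cdot u ,
\end{equation}
where $\eta = \eta(s) \ne 0$ is a conormal vector of the mirror. Reflection at $x$ changes the direction $u$ to $P u$, where
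\begin{equation}
\label{eq:reflection}
 P u = u - \frac{2 \, \eta \cdot u}{\eta \cdot G_x^{-1} \eta} \, G_x^{-1} \eta .
\end{equation}
The matrix $P$ depends only on $s$ and $t$, and we have $P^2 = I$ and $G_x(P u, P u) = G_x(u, u)$.

\subsection{Taylor series}
\label{sec:taylor}

The Taylor series at the fixed chain of smooth functions on the manifold of chains belong to a ring of formal power series over $\R$. Let $\K$ be its field of fractions. We use the same symbol for a smooth function and its Taylor series. All derivatives introduced above are derivations of $\K$, and~\eqref{eq:distance}--\eqref{eq:reflection} are identities in $\K$.

Let $\kk \sub \K$ be the field of fractions of the ring of formal power series in $t - t_0$. For a vertex $x = x(s)$, let $\K_x \sub \K$ be the field of fractions of the ring of formal power series in $s - s_0$ and $t - t_0$, where $s_0$ corresponds to the fixed chain. The field $\K_x$ contains $\kk$ and the entries of $x$, $\partial_{s_j} x$, $\eta$, $G_x$ and $P$. It is annihilated by every $\delta_i$ and preserved by $\partial_{s_j}$ and $\partial_t$. The elements $b_2, \dots, b_d$ are algebraically independent over $\K_x$. Finally,
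\begin{equation}
\label{eq:anisotropic}
 G_x(\xi, \xi) \ne 0 \qquad \text{for every nonzero } \xi \in \K^d .
\end{equation}
To see this, clear the denominators and consider the terms of lowest degree, using the fact that $G_x$ is positive definite at the fixed chain.

The link between measure and Taylor series is the following familiar fact.

\begin{lemma}
\label{lem:flat}
Let $g$ be a smooth function on an open subset of $\R^n$, and consider a product of $n$ non-atomic $\sigma$-finite Borel measures on $\R$. The Taylor series of $g$ is zero at almost every point of $\{g = 0\}$.
\end{lemma}

\begin{proof}
The set $\{g = 0, \, \partial_i g \ne 0\}$ meets every line parallel to the $i$-th axis in a countable set, so it is null by Fubini's theorem. It remains to apply this to all partial derivatives of $g$.
\end{proof}

\subsection{Valuation rings and derivations}
\label{sec:rings}

All rings below are subrings of $\K$ containing $\Q$, and all derivations are derivations of $\K$. We write $A B$ for the ring generated by $A$ and $B$. The maximal ideal of a local ring $V$ is denoted by $\mm_V$, and $V$ \emph{dominates} a local ring $R$ if $R \sub V$ and $\mm_R \sub \mm_V$. Every local subring of $\K$ is dominated by a valuation ring of $\K$, see~\cite[Theorem~10.2]{matsumura}. We abbreviate `discrete valuation ring' to DVR. If $R \sub V$ are DVRs and $\mm_V$ contains a nonzero element of $R$, then $V$ dominates $R$, because $\mm_R$ is the only nonzero prime ideal of $R$.

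\begin{lemma}
\label{lem:constants}
Let $V$ be a DVR, and let $\delta$ be a derivation which preserves $V$ but not $\mm_V$. Then every nonzero $c \in \Frac V$ such that $\delta c = 0$ is a unit of $V$.
\end{lemma}

\begin{proof}
Let $\varpi$ generate $\mm_V$. Since $\delta(\varpi g) = g \, \delta \varpi + \varpi \, \delta g$, the assumption means that $\delta \varpi$ is a unit. Write $c = \varpi^n g$ with a unit $g$. Then $n g \, \delta \varpi + \varpi \, \delta g = 0$, and so $n = 0$.
\end{proof}

We say that a DVR $V$ is a \emph{branch} of a ring $A$ if $V$ is a localisation of a ring $A'$ such that $A \sub A' \sub \Frac A$ and $A'$ is integral over $A$. Part~(b) of the next result is due to Seidenberg~\cite{seidenberg}. The lemma that follows it rests on the classical linear disjointness of a differential field from new constants. Both are proved in the Appendix.

\begin{lemma}
\label{lem:branch}
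\begin{enumerate}
\item[(a)] If $A$ is Noetherian and $\eps \in A$ is neither zero nor a unit, then $A$ has a branch $V$ with $\eps \in \mm_V$.
\item[(b)] A derivation which preserves a ring $A$ preserves every branch of $A$.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem:extension}
Let $V$ and $\delta$ be as in Lemma~\ref{lem:constants}, and let $C = \{ c \in \K : \delta c = 0 \}$. Then some localisation of $V C$ is a DVR which dominates $V$.
\end{lemma}

\section{Proofs}
\label{sec:proofs}

In Sections~\ref{sec:admissible}--\ref{sec:length} we work with a fixed chain in one of the settings (A), (B), (C).

\subsection{Admissible rings}
\label{sec:admissible}

The following notion replaces the passage to a generic isotropic line.

\begin{definition}
A DVR $R \sub \K$ is \emph{admissible} for an edge with coordinates $(a, b)$ if $R$ contains $\kk$ and all $a_i$, $b_i$, it is preserved by all $\partial_{a_i}$, $\partial_{b_i}$ and by $\partial_t$, and $\eps \in \mm_R$.
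\end{definition}

Admissible rings exist. Indeed, $\eps$ is a non-constant element of the polynomial ring $\kk[a, b]$, and it suffices to localise this ring at an irreducible factor of $\eps$.

\begin{lemma}
\label{lem:generic}
Let $R$ be a DVR which contains $b_2, \dots, b_d$, and let $\eps \in \mm_R$. Suppose that either
\begin{enumerate}
\item[(i)] $F = \K_x$ for an endpoint $x$ of the edge, and $\delta = \delta_2$; or
\item[(ii)] $\kappa = 0$, $F = \kk$ and $\delta = \partial_{b_2}$.
\end{enumerate}
If $F \sub R$ and $\delta$ preserves $R$, then every polynomial in $F[b]$ which is not divisible by $\eps$ is a unit of $R$. In particular, this applies to nonzero polynomials of degree at most one.
\end{lemma}

\begin{proof}
In both cases $\eps = G_x(u, u)$ belongs to $F[b]$, and $\delta$ annihilates $F' = F(b_3, \dots, b_d)$. The element $\delta^2 \eps = 2 (G_x)_{22}$ is a nonzero element of $F$, so $\delta$ does not preserve $\mm_R$. By Lemma~\ref{lem:constants}, $F' \sub R$.

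As an element of $F'[b_2]$, the polynomial $\eps$ has degree two, and it has no root in $F'$ by~\eqref{eq:anisotropic}. Hence it is irreducible, and it generates the proper ideal $\mm_R \cap F'[b_2]$. Since its leading coefficient lies in $F$, an element of $F[b]$ which is divisible by $\eps$ in $F'[b_2]$ is divisible by $\eps$ in $F[b]$.
\end{proof}

\begin{lemma}
\label{lem:frames}
Let $x$ be an endpoint of an edge, and let $R$ be a DVR which contains $\K_x$ and $b_2, \dots, b_d$, with $\eps \in \mm_R$. Then $R$ is admissible for this edge if and only if it is preserved by all $\partial_{s_j}$, $\delta_i$ and by $\partial_t$.
\end{lemma}

\begin{proof}
The elements $a_i = x_i - b_i x_1$ and the coefficients in~\eqref{eq:frames} belong to $R$, which proves necessity. Conversely, if $R$ is preserved by $\delta_2$, then $\det J$ is a unit of $R$ by~\eqref{eq:det} and Lemma~\ref{lem:generic}(i). Thus~\eqref{eq:frames} can be solved for $\partial_{a_i}$ and $\partial_{b_i}$ with coefficients in $R$.
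\end{proof}

\subsection{Vertices do not escape to infinity}
\label{sec:finite}

The next lemma is the place where the distinction between the three settings matters.

\begin{lemma}
\label{lem:finite}
Let $R$ be admissible for an edge, and let $x$ be an endpoint of this edge. Then $\eps$ is not a unit of $R[x_1]$.
\end{lemma}

\begin{proof}
In setting~(C) we have $f((0, a) + x_1 u) = 0$. This is a polynomial equation for $x_1$ over $R$, with leading coefficient $f_*(1, b)$. By the assumption on $f_*$, this coefficient is not divisible by $\eps = 1 + |b|^2$, so it is a unit of $R$ by Lemma~\ref{lem:generic}(ii). Therefore $R[x_1]$ is integral over $R$, and a non-unit of $R$ remains a non-unit in $R[x_1]$.

In settings~(A) and~(B), suppose that $\eps$ is a unit of $R[x_1]$. Then $x_1$ belongs to no local ring which dominates $R$. Let $\rho = 1 / x_1$. A valuation ring of $\K$ dominating $R$ must contain $\rho$, and hence $\eps$ is not a unit of $R[\rho]$. By Lemma~\ref{lem:branch}(a), $R[\rho]$ has a branch $V$ with $\eps \in \mm_V$. It dominates $R$, so $x_1 \notin V$, that is, $\rho \in \mm_V$. Lemmas~\ref{lem:branch}(b) and~\ref{lem:constants} now show that
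\begin{equation}
\label{eq:tangent}
 \text{a derivation which maps $R$ into $R[\rho]$ and annihilates $\rho$ preserves $\mm_V$.}
\end{equation}

In setting~(B) we apply~\eqref{eq:tangent} to $\partial_t$, which annihilates $\rho$ because the mirror does not depend on $t$. We find that $H(u, u) = \partial_t \eps$ belongs to $\mm_V \cap R = \mm_R$. By Lemma~\ref{lem:generic}(ii), $H(u, u)$ is divisible by $\eps = (I + t H)(u, u)$ in $\kk[b]$. Comparing degrees, we get $H = c (I + t H)$ for some $c \in \kk$. This is impossible, since $H$ is not a multiple of $I$.

In setting~(A) we apply~\eqref{eq:tangent} to $\rho \delta_i = \rho \partial_{b_i} - \partial_{a_i}$. For $g \in \mm_R$ we obtain
\[
 \partial_{a_i} g = \rho \, \partial_{b_i} g - \rho \, \delta_i g \in \mm_V \cap R = \mm_R .
\]
Thus every $\partial_{a_i}$ preserves $\mm_R$. By~\eqref{eq:eps}, the elements
\[
 2 \eps - \sum_{i = 2}^d a_i \, \partial_{a_i} \eps = 2 |u|^2 \qquad \text{and} \qquad \partial_{a_i}^2 \eps = 2 \kappa (|u|^2 - b_i^2)
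\]
belong to $\mm_R$. Since $\kappa \ne 0$, so do all $b_i^2$, and hence also $1 = |u|^2 - |b|^2$, a contradiction.
\end{proof}

\begin{remark}
\label{rem:circle}
For a fixed Euclidean metric and general mirrors, the construction that we are carrying out can fail at this step. For a chord of the unit circle with endpoints $(\cos \theta_j, \sin \theta_j)$, $j = 0, 1$, one has $1 / \eps = \tfrac{1}{2} (1 - \cos(\theta_0 + \theta_1))$. Therefore $\eps$ is a unit of every ring which contains $b_2$ and the coordinates of both endpoints.
\end{remark}

\subsection{Passing through a vertex}
\label{sec:vertex}

We first adjoin all functions on the mirror, and then we reflect.

\begin{lemma}
\label{lem:vertex}
Let $R$ be admissible for an edge, and let $x$ be an endpoint of this edge. Then there is a ring $R'$, admissible for the same edge, which dominates $R$ and contains $\K_x$.
\end{lemma}

\begin{proof}
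By Lemmas~\ref{lem:finite} and~\ref{lem:branch}(a), $R[x_1]$ has a branch $V$ with $\eps \in \mm_V$. It dominates $R$, and it contains all coordinates $x_i = a_i + b_i x_1$ of $x$. By~\eqref{eq:frames}, each $\delta_i$ maps $R$ into $R[x_1]$, and $\delta_i x_1 = 0$. Hence $\delta_i$ preserves $R[x_1]$, and by Lemma~\ref{lem:branch}(b) it preserves $V$.

We claim that some $\delta_i$ does not preserve $\mm_V$. Otherwise, $\mm_V$ contains
\[
 \eps = G_x(u, u) , \qquad \delta_i \eps = 2 (G_x u)_i , \qquad \delta_i \delta_j \eps = 2 (G_x)_{ij} \qquad (i, j \ge 2) ,
\]
and therefore it contains all entries of $G_x$. In settings~(B) and~(C) this is impossible, because these entries lie in the field $\kk \sub V$ and not all of them are zero. In setting~(A), the identity $G_x x = x$ shows that all coordinates of $x$ are in $\mm_V$. But then $G_x$ is congruent to $I$ modulo $\mm_V$, again a contradiction. The claim follows.

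Let $\delta$ be such a derivation $\delta_i$, and let $C$ be the field of its constants in $\K$. Note that $\K_x \sub C$. By Lemma~\ref{lem:extension}, a localisation $R'$ of $V C$ is a DVR dominating $V$, and hence also $R$. It remains to verify the condition of Lemma~\ref{lem:frames}.

The derivations $\partial_{s_j}$, $\delta_j$ and $\partial_t$ commute with $\delta$, so they preserve $C$. By~\eqref{eq:frames}, they map $R$ into $R \K_x \sub R C$. Thus they preserve $R C$. Recall that $V$ is a localisation of a ring $A' \sub \Frac R[x_1]$ which contains $R[x_1]$ and is integral over it. Since $x_1 \in C$, the ring $A' C$ is integral over $R C$ and contained in $\Frac (R C)$, and $R'$ is its localisation. In other words, $R'$ is a branch of $R C$, and Lemma~\ref{lem:branch}(b) completes the proof.
\end{proof}

\begin{lemma}
\label{lem:reflect}
Let $1 \le j < N$ and $x = x^j$. If $R$ is admissible for $\Lambda_j$ and contains $\K_x$, then $R$ is admissible for $\Lambda_{j + 1}$.
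\end{lemma}

\begin{proof}
We mark with a prime the objects associated with $\Lambda_{j + 1}$. By~\eqref{eq:reflection}, $u' = P u / h$, where $h = (P u)_1$ is a nonzero polynomial in $\K_x[b]$ of degree at most one. By Lemmas~\ref{lem:frames} and~\ref{lem:generic}(i), $h$ is a unit of $R$. Hence $b_i' \in R$, and $\eps' = \eps / h^2 \in \mm_R$.

Let $\partial$ be one of the coordinate derivatives of the system $(s, b', t)$. It preserves $\K_x[b']$, which is a subring of $R$. Since $P u' = u / h$, we have $b_i = (P u')_i / (P u')_1$, and the denominator $1 / h$ is a unit of $R$. Therefore $\partial b_i \in R$. By the chain rule, $\partial$ is a linear combination, with coefficients in $R$, of the coordinate derivatives of the system $(s, b, t)$. These preserve $R$ by Lemma~\ref{lem:frames}, and hence so does $\partial$. It remains to apply Lemma~\ref{lem:frames} to $\Lambda_{j + 1}$.
\end{proof}

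\subsection{The length of a chain}
\label{sec:length}

We now come to the key result.

\begin{proposition}
\label{prop:length}
Suppose that the Taylor series of $L$ at the fixed chain depends only on $t$. Then $\kappa = 1$, and the length of this chain is an integer multiple of $\pi$.
\end{proposition}

\begin{proof}
Start with a ring admissible for $\Lambda_1$, and apply Lemma~\ref{lem:vertex} to $x^0$ and then to $x^1$. By Lemma~\ref{lem:reflect}, the resulting ring is admissible for $\Lambda_2$. Apply Lemma~\ref{lem:vertex} to $x^2$, and continue in this way until $x^N$ is reached. Each ring dominates the previous ones. We thus obtain a local ring which contains $\K_{x^0}, \dots, \K_{x^N}$, and whose maximal ideal contains the elements $\eps_1, \dots, \eps_N$ associated with the edges. Let $W$ be a valuation ring of $\K$ which dominates it.

By~\eqref{eq:distance},
\[
 S(\ell_j)^2 = \frac{(x_1^j - x_1^{j - 1})^2 \, \eps_j}{(1 + \kappa |x^{j - 1}|^2) (1 + \kappa |x^j|^2)} \, .
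\]
The two factors in the denominator are nonzero elements of the fields $\K_{x^{j - 1}}$ and $\K_{x^j}$, so they are units of $W$. Hence $S(\ell_j)^2 \in \mm_W$. Since $W$ is a valuation ring, $S(\ell_j) \in \mm_W$. Moreover, $S'(\ell_j) \in W$, because $S'(\ell_j)^2 = 1 - \kappa S(\ell_j)^2$. The addition formulae for $S$ and $S'$ now give $S(L) \in \mm_W$.

On the other hand, by assumption $S(L)$ belongs to the field $\kk \sub W$. Therefore $S(L) = 0$ in $\K$, and in particular $S(L)$ vanishes at the fixed chain. As $L > 0$, this is only possible when $S = \sin$ and $L$ is a multiple of $\pi$.
\end{proof}

\subsection{Periodic trajectories}
\label{sec:periodic}

A periodic trajectory with $N \ge 1$ reflections defines a chain with $x^N = x^0$ and $\Gamma_N = \Gamma_0$. Parametrise nearby chains by $(y, t) \in U \times T$, where $y = (s, b)$ describes $x^0$ and the direction of the first edge, $U \sub \R^{2 d - 2}$ is open, and $T$ is an open interval. Let $\Phi(y, t)$ be the coordinates, in the same system, of $x^N$ and of the direction of the last edge after reflection at $x^N$. For $U$ and $T$ small enough, $\Phi$ is smooth, and the periodic trajectories in this family belong to
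\[
 E = \{ (y, t) \in U \times T : \Phi(y, t) = y \} .
\]
Let $E^*$ be equal to $E$ if $\kappa \ne 1$, and to the set of points of $E$ at which $\sin L \ne 0$ if $\kappa = 1$.

\begin{lemma}
\label{lem:null}
In each of the settings (A), (B), (C), the section $E^*_t = \{ y : (y, t) \in E^* \}$ has Lebesgue measure zero for all but countably many $t \in T$.
\end{lemma}

\begin{proof}
Suppose that this is false. The set $E^*$ is a countable union of compact sets, so there are a compact $Q \sub E^*$ and $c > 0$ such that $\{ t : |Q_t| \ge c \}$ is uncountable. This set is closed, since $|Q_t|$ is upper semicontinuous in $t$. Hence it contains a Cantor set, and so it carries a non-atomic probability measure $\nu$. Then $E^*$ has positive measure with respect to the product of the Lebesgue measure and $\nu$. Below, `almost everywhere' refers to this product.

For fixed $t$, let $\theta_t$ be the one-form on $U$ which assigns to a variation of $y$ the scalar product of the variation of $x^0$ with the initial unit velocity. Reflection does not change the tangential part of the velocity. Therefore, by the first variation formula, the contributions of $x^1, \dots, x^{N - 1}$ to the differential of $L$ cancel, and at every point of $E$,
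\[
 d_y L = \theta_t \circ d_y \Phi - \theta_t .
\]
By Lemma~\ref{lem:flat}, applied to the components of $\Phi(y, t) - y$, the differential $d_y \Phi$ is the identity almost everywhere in $E$. Hence $d_y L = 0$ almost everywhere in $E$. By Lemma~\ref{lem:flat} again, at almost every point of $E$ the Taylor series of all $\partial L / \partial y_i$ are zero, that is, the Taylor series of $L$ depends only on $t$. According to Proposition~\ref{prop:length}, no such point belongs to $E^*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:curved} and~\ref{th:flat}]
For Theorem~\ref{th:curved} we use setting~(A), and for Theorem~\ref{th:flat}(b), setting~(C). For Theorem~\ref{th:flat}(a) we use setting~(B), with $H(u, u) = u_1^2$ in the original coordinates. Indeed, the Euclidean billiard in $D_r$ is isometric to the billiard in $D$ with the metric $I + t H$, where $t = r^2 - 1$.

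A periodic trajectory without reflections can only occur on the sphere, and then it has length $2 \pi$. By the Lindel\"of property, all other periodic trajectories, for all $N$, all $t$ and all choices of the initial vertex, are covered by countably many of the families considered above. By Lemma~\ref{lem:null}, for all $t$ outside of a countable set, all the corresponding sections $E^*_t$ are null. In settings~(A) and~(C) the billiard does not depend on $t$, so there is no exception.

Finally, a unit vector tangent to a periodic trajectory is obtained from the data $y$ at the preceding reflection by following a geodesic for some time $\tau$. The map which takes $(y, \tau)$ to this vector is a smooth map between manifolds of dimension $2 d - 1$, and so it takes the null set $E^*_t \times \R$ to a null set.
\end{proof}

\subsection{Hyperbolic manifolds}
\label{sec:manifolds}

In Proposition~\ref{prop:length} the chain is not required to be closed. This leads to the following extension of Theorem~\ref{th:curved}.

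\begin{proposition}
Every compact Riemannian manifold $M$ of dimension $d \ge 2$, with smooth boundary and constant sectional curvature $-1$, is non-periodic. Consequently, \eqref{eq:weyl} holds on $M$.
\end{proposition}

\begin{proof}
Closed geodesics which do not meet $\partial M$ are non-degenerate, because the curvature is negative, and so there are only countably many of them. Consider a periodic trajectory with reflections. Continuing a local isometry into $\Hyp^d$ along this trajectory, we turn the family of nearby trajectories into a family of chains in $\Hyp^d$, in general not closed, with the same length function $L$. The proof of Lemma~\ref{lem:null} now applies, with $\Phi$ and $\theta_t$ defined on $M$, and with Proposition~\ref{prop:length} used in $\Hyp^d$. The rest of the argument is unchanged.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
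(a) Let $\pp$ be a prime ideal of $A$ which is minimal over $\eps A$. By Krull's principal ideal theorem~\cite[Theorem~13.5]{matsumura}, $A_\pp$ is a Noetherian domain of dimension one. By the Krull--Akizuki theorem~\cite[Theorem~11.7]{matsumura}, its integral closure in $\Frac A$ is a Dedekind domain, and each maximal ideal of this closure lies over $\pp A_\pp$. The localisation $V$ at such an ideal is a DVR with $\eps \in \mm_V$. It is a localisation of the integral closure of $A$, so it is a branch of $A$.

(b) Let $\delta$ preserve $A$, and let $V$ be a branch of $A$. By the quotient rule, it suffices to show that $\delta g \in V$ for every $g \in \Frac A$ which is integral over $A$. Since $A[g]$ is a finite $A$-module, there is a nonzero $c \in A$ such that $c g^n \in A$ for all $n \ge 0$. The map
\[
 e(h) = \sum_{n = 0}^\infty \frac{\delta^n h}{n!} \, X^n
\]
is a ring homomorphism from $\K$ to $\K[[X]]$, and it takes $A$ into $A[[X]]$. Therefore
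\[
 c \, e(c) \, (e(g) - g)^n = \sum_{j = 0}^n \binom{n}{j} (-1)^j \, c g^j \, e(c g^{n - j}) \in A[[X]] .
\]
The coefficient of $X^n$ on the left-hand side is $c^2 (\delta g)^n$. Thus $c^2 (\delta g)^n \in V$ for all $n$, and since $V$ is a DVR, $\delta g \in V$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extension}]
Let $\varpi$ generate $\mm_V$, and let $C_0 = C \cap \Frac V$. By Lemma~\ref{lem:constants}, $C_0$ is a subfield of $V$. Suppose that
\[
 g = r_1 c_1 + \dots + r_n c_n ,
\]
where $c_i \in C$, and $r_1, \dots, r_n \in V$ are linearly independent over $C_0$. Then the Wronskian $w = \det (\delta^{j - 1} r_i)_{i, j = 1}^n$ is a nonzero element of $V$, see~\cite[Theorem~3.7]{kaplansky}. Since $\delta^j g = \sum_i (\delta^j r_i) c_i$, Cramer's rule gives
\begin{equation}
\label{eq:cramer}
 w c_i \in V g + V \delta g + \dots + V \delta^{n - 1} g .
\end{equation}
In particular, $g = 0$ implies that all $c_i$ are zero. Hence $B = V C$ is isomorphic to $V \otimes_{C_0} C$, and $B / \varpi B$ is isomorphic to $(V / \mm_V) \otimes_{C_0} C$. The latter ring is a tensor product of two fields over a field of characteristic zero, so it is nonzero and reduced, see~\cite[\S 26]{matsumura}.

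Let $\pp$ be a prime ideal of $B$ which is minimal over $\varpi B$, and let $V' = B_\pp$. The ring $V' / \varpi V'$ is reduced and has only one prime ideal, so it is a field. Thus $\mm_{V'} = \varpi V'$, and $V'$ dominates $V$. To prove that $V'$ is a DVR, it remains to show that the ideal $\mathfrak{a} = \bigcap_{j \ge 1} \varpi^j V'$ is zero.

The derivation $\delta$ preserves $B$ and $V'$, and it maps $\varpi^j V'$ into $\varpi^{j - 1} V'$. Hence it preserves $\mathfrak{a}$. If $\mathfrak{a} \ne 0$, then $\mathfrak{a}$ contains a nonzero $g \in B$, which we write as above, with $c_1 \ne 0$. As $c_1$ is a unit of $V'$, \eqref{eq:cramer} shows that $w \in \mathfrak{a}$. But $w$ is a unit of $V$ times $\varpi^j$ for some $j \ge 0$. Therefore $\varpi^j \in \varpi^{j + 1} V'$, which is impossible, because $\varpi$ is not a unit of $V'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bknz}
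V.~Blumen, K.~Y.~Kim, J.~Nance, V.~Zharnitsky,
\emph{Three-period orbits in billiards on the surfaces of constant curvature}.
Int. Math. Res. Not. 2012(21) (2012) 5014--5024.

\bibitem{cfs}
I.~P.~Cornfeld, S.~V.~Fomin, Ya.~G.~Sinai,
\emph{Ergodic Theory}.
Springer, New York, 1982.

\bibitem{g14}
A.~Glutsyuk,
\emph{On odd-periodic orbits in complex planar billiards}.
J.~Dyn. Control Syst. 20 (2014) 293--306.

\bibitem{g17}
A.~Glutsyuk,
\emph{On 4-reflective complex analytic planar billiards}.
J.~Geom. Anal. 27 (2017) 183--238.

\bibitem{gk}
A.~Glutsyuk, Yu.~Kudryashov,
\emph{No planar billiard possesses an open set of quadrilateral trajectories}.
J.~Mod. Dyn. 6 (2012) 287--326.

\bibitem{i80}
V.~Ivrii,
\emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}.
Funct. Anal. Appl. 14 (1980) 98--106.

\bibitem{i17}
V.~Ivrii,
\emph{Spectral asymptotics for fractional Laplacians}.
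Contemp. Math. 693 (2017) 159--170, arXiv:1603.06364.

\bibitem{kkm}
K.~Kaleta, M.~Kwa\'snicki, J.~Ma{\l}ecki,
\emph{Asymptotic estimate of eigenvalues of pseudo-differential operators in an interval}.
J.~Math. Anal. Appl. 439 (2016) 896--924.

\bibitem{kaplansky}
I.~Kaplansky,
\emph{An Introduction to Differential Algebra}.
Hermann, Paris, 1957.

\bibitem{kkms}
T.~Kulczycki, M.~Kwa\'snicki, J.~Ma{\l}ecki, A.~St\'os,
\emph{Spectral properties of the Cauchy process on half-line and interval}.
Proc. London Math. Soc. 101 (2010) 589--622.

\bibitem{k12}
M.~Kwa\'snicki,
\emph{Eigenvalues of the fractional Laplace operator in the interval}.
J.~Funct. Anal. 262 (2012) 2379--2402.

\bibitem{matsumura}
H.~Matsumura,
\emph{Commutative Ring Theory}.
Cambridge University Press, Cambridge, 1986.

\bibitem{ps}
V.~Petkov, L.~Stojanov,
\emph{On the number of periodic reflecting rays in generic domains}.
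Ergodic Theory Dynam. Systems 8 (1988) 81--91.

\bibitem{rychlik}
M.~R.~Rychlik,
\emph{Periodic points of the billiard ball map in a convex domain}.
J.~Differential Geom. 30 (1989) 191--205.

\bibitem{sv}
Yu.~Safarov, D.~Vassiliev,
\emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}.
Amer. Math. Soc., Providence, 1997.

\bibitem{seidenberg}
A.~Seidenberg,
\emph{Derivations and integral closure}.
Pacific J.~Math. 16 (1966) 167--173.

\bibitem{vorobets}
Ya.~B.~Vorobets,
\emph{On the measure of the set of periodic points of a billiard}.
Math. Notes 55 (1994) 455--460.

\bibitem{zhang}
C.~Zhang,
\emph{Eigenvalues and eigenfunctions of the fractional Laplacian on the interval}.
Preprint, 2026, arXiv:2608.23457.

\end{thebibliography}

\end{document}
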